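# Integral weight determinacy: Orlik's conjectures for weighted homogeneous singularities

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $f\in\mathbb C[z_1,\dots,z_N]$, $N\ge2$, be weighted homogeneous of degree $d$, with an isolated critical point at $0$. The weights $w_i$ are positive integers with greatest common divisor $1$. We assume $w_i\le d/2$, which is no loss of generality [Sa]. Put $u_i=d/\gcd(d,w_i)$.

Let $K$ be the link of $f$. Let $M$ be the middle integral homology of the Milnor fibre, regarded as a $\mathbb Z[t]$-module through the monodromy. By Milnor and Orlik [MO], the cyclotomic polynomial $\Phi_m$ occurs in the characteristic polynomial with multiplicity
$$\nu(m)=\sum_{I:\ m\mid u_I}(-1)^{N-|I|}\frac1{u_I}\prod_{i\in I}\frac d{w_i},\qquad u_I=\operatorname{lcm}(u_i:i\in I).$$
Define
$$p_j=\prod_{\nu(m)\ge j}\Phi_m,\qquad L=\bigoplus_{j\ge1}\mathbb Z[t]/(p_j).$$

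### Previous results

The weight determinacy theorem of Hirst, Sá Earp and Silva [HSS] comes with closed formulae for the graded Milnor algebra and the Sasakian Hodge numbers. These give $M\otimes\mathbb C$ and the Betti numbers of $K$. They leave open the torsion of the Calabi–Yau links (those with $d=\sum w_i$) of dimensions 7 and 9.

The integral versions are two conjectures made by Orlik in 1972 [Or]:

* **Monodromy conjecture:** $M\cong L$.
* **Link conjecture:** $H_{N-2}(K;\mathbb Z)\cong L/(t-1)L$ for $N\ge3$.

The best previous result that I know is due to Hertling and Mase [HM1]. They prove both conjectures for Thom–Sebastiani sums of chain and cycle polynomials, that is, for invertible polynomials. The link conjecture was also known for $N\le4$; see [BGS]. Recent applications such as [IK, JKPW] still rely on the invertible case.

### New results

**Theorem A.** For every $f$ and every prime $p$, $M\otimes\mathbb Z_p\cong L\otimes\mathbb Z_p$. Moreover $M\oplus M\cong L\oplus L$ over $\mathbb Z[t]$.

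For a prime power $q>1$ dividing $d$, put $I_q=\{i:q\nmid u_i\}$. Define
$$b(I)=\sum_{J\subseteq I}\frac{(-1)^{|I|-|J|}}{u_J}\prod_{i\in J}\frac d{w_i},\qquad k_q=\begin{cases}b(I_q)&\text{if }N-|I_q|\text{ is odd},\\0&\text{otherwise.}\end{cases}$$

**Theorem B.** Orlik's link conjecture holds for every $f$ with $N\ge3$. Explicitly,
$$H_{N-2}(K;\mathbb Z)\cong\mathbb Z^{\nu(1)}\oplus\bigoplus_{j\ge1}\mathbb Z/d_j,\qquad d_j=\prod_{q=p^s:\ k_q\ge j}p .$$

Since $K$ is $(N-3)$-connected, this determines all its integral homology. In particular it answers the torsion question of [HSS] in every dimension.

Call the weights **exceptional** if some proper divisor $e$ of $d$ has both of the following properties:

* at least four indices $i$ satisfy $u_i\mid e$;
* among these indices are $i,j$ such that $w_i\nmid d$ and $u_i/u_j=(d-w_j)/w_i$ is an even integer.

**Theorem C.** If the weights are not exceptional, then $M\cong L$. In particular, Orlik's monodromy conjecture holds

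1. whenever $d$ is odd;
2. whenever $N\le4$;
3. for all Calabi–Yau weights with $N\le5$, including the 7555 threefold systems.

For case 3, note that a nontrivial power of $\operatorname{diag}(e^{2\pi i w_j/d})$ has determinant 1, so it moves at least two coordinates.

The proof also settles a conjecture of K. Saito, recorded as Problem 5 in [HZ].

**Theorem D.** The monodromy has an eigenvalue of order $d$ or $d/2$.

I do not prove $M\cong L$ for exceptional weights. There the remaining obstruction is a collection of ideal classes of order at most 2 (Section 3).

## 2. The $p$-adic structure

The group $G$ of $d$-th roots of unity, generated by $t=e^{2\pi i/d}$, acts on $z_i$ through a character $\ell_i$ of order $u_i$. For small $\delta>0$,
$$W=\{z\in S^{2N-1}: f(z)\in[\delta,\infty)\}$$
is a compact Milnor fibre, and $t$ induces the monodromy [Mi].

For $e\mid d$, let $V_e$ be the fixed space of $t^e$ and put $n(e)=\dim V_e$. The restriction $f|_{V_e}$ has an isolated critical point, and its Milnor fibre is $W\cap V_e$. This fibre is empty if $V_e=0$.

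Put $\Lambda_m=\mathbb Z[t]/(t^m-1)$ and $F_m=\mathbb Q[t]/(\Phi_m)$. Triangulate $W$ equivariantly [Il]. Let $C^e$ be the augmented chain complex of $W\cap V_e$, with the augmentation term in degree $0$. It is a sum of modules $\Lambda_c$ with $c\mid e$, one for each orbit of size $c$, and we fix a cell generating each summand. Its homology is torsion-free and concentrated in degree $n(e)$ [Mi].

Let $\nu(e,m)$ be the multiplicity of $\Phi_m$ in this homology, and put $\chi(e,m)=(-1)^{n(e)}\nu(e,m)$. If $\kappa_c$ is the signed number of summands $\Lambda_c$, then
$$\chi(e,m)=\sum_{m\mid c\mid e}\kappa_c .$$

**Lines and edges.** Fix a prime $p$. Write $e=e'p^a$ with $p\nmid e'$, and fix $m'\mid e'$. The divisors $m_s=m'p^s$, $0\le s\le a$, form a *$p$-line*. Any two of them form an *edge*. Write
$$e_j=e'p^j,\qquad n_j=n(e_j),\qquad \nu_j(s)=\nu(e_j,m_s),\qquad \chi_j(s)=\chi(e_j,m_s).$$
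The last two numbers vanish for $s>j$. The formula for $\chi$ gives
$$\chi_j(s)=\chi_j(i)-\chi_{s-1}(i)\qquad(i<s\le j+1).\tag{1}$$
In particular, $\nu_j(s)=\nu_j(i)$ if and only if $\nu_{s-1}(i)=0$.

Put $O=\mathbb Z_p\otimes\mathbb Z[\zeta_{m'}]$, $\Gamma_j=O[x]/(x^{p^j}-1)$ and $\varphi_i=\Phi_{p^i}(x)$. Through $t\mapsto\zeta_{m'}x$, the ring $\mathbb Z_p\otimes\Lambda_{e_j}$ is the product of the rings $\Gamma_j$ over all $m'\mid e'$. Let $C^{(j)}$ be the corresponding factor of $\mathbb Z_p\otimes C^{e_j}$, and let $M^{(j)}$ be its homology.

**Torsion.** Let $h$ generate the top exterior power of the homology of $C^e\otimes_{\mathbb ZG}F_m$. Write $\tau(e,m;h)$ for the Reidemeister torsion, with the homology adjoined in degree $n(e)+1$. Our convention is that an isomorphism from degree $q+1$ to degree $q$ contributes $\det^{(-1)^q}$. Thus multiplying $h$ by $c$ multiplies $\tau$ by $c^{(-1)^{n(e)}}$. We omit $h$ when $\nu(e,m)=0$.

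The symbol $\doteq$ means equality up to a factor in $\mathbb Q^\times$. This factor may depend on $m$.

**Lemma 1.** Each $M^{(j)}$ is a direct sum of modules $\Gamma_j/(g)$, where the polynomials $g$ are products of distinct $\varphi_i$ and are totally ordered by divisibility.

For suitable generators of these summands, let $h_j(s)$ be the exterior product of those with $\varphi_s\mid g$. There are units $\eta_l\in\Gamma_l^\times$ such that, in $F_{m_s}\otimes\mathbb Q_p$ and for all $s\le j$,
$$\tau(e_j,m_s;h_j(s))\doteq\eta_s\cdots\eta_j\prod_{i<s}\varphi_i^{E_j(s,i)},\qquad E_j(s,i)=-\chi_{s-1}(i)\Big\lceil\frac{n_j-n_{s-1}}2\Big\rceil .\tag{2}$$

The use of syzygies below is related to Yalçın's work on equivariant Moore spaces [Y].

*Proof.* For $j=0$ we have a free $O$-complex with free homology, and both claims are clear.

Let $j\ge1$, $\Gamma=\Gamma_j$ and $r=n_j-n_{j-1}$. If $r=0$, then $C^{(j)}=C^{(j-1)}$ and there is nothing to prove. Assume $r\ge1$. The ring $\Gamma$ is a product of local rings. All ranks below agree on its factors, so we treat the factors simultaneously.

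The quotient $C^{(j)}/C^{(j-1)}$ is a finite free $\Gamma$-complex. Its homology is $O$-free and lies in degrees $n_{j-1}+1$ and $n_j$. The terms below this range split off by projectivity. The terms above it split off because $\operatorname{Hom}_O(\Gamma,O)\cong\Gamma$, so that an injection of a free $\Gamma$-module with torsion-free cokernel splits. The homology sequence therefore gives an exact sequence
$$0\to M^{(j)}\to P_r\to\dots\to P_1\to M^{(j-1)}\to0$$
with each $P_i$ free.

For a summand $\Gamma/(g)$ of $M^{(j-1)}$, put $g^*=(x^{p^j}-1)/g$. Its minimal resolution has differentials $g,g^*,g,\dots$. Our sequence is the direct sum of the truncations of these resolutions and of identity maps $\Gamma\to\Gamma$.

Hence $M^{(j)}$ is the sum of a free module and the modules $\Gamma/(g)$ if $r$ is even, or the modules $\Gamma/(g^*)$ if $r$ is odd. This proves the first claim.

Now evaluate at a root of $\varphi_s$, and put $\epsilon=(-1)^{n_{j-1}}$. In passing from $j-1$ to $j$, the torsion acquires a unit $\eta_j$ from the changes of $\Gamma$-bases. It also acquires, for each $g$, the factor
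$$g^{-\epsilon\lceil r/2\rceil}\ \text{ if }\varphi_s\nmid g,\qquad (g^*)^{\epsilon\lfloor r/2\rfloor}\ \text{ if }\varphi_s\mid g .$$
For $i>s$, the value of $\varphi_i$ is $p$.

For $i<s$, put $\Delta=\nu_{j-1}(i)-\nu_{j-1}(s)$. Since the $g$ are nested, the exponent of $\varphi_i$ is $-\epsilon\Delta\lceil r/2\rceil$ if $\Delta\ge0$, and $-\epsilon\Delta\lfloor r/2\rfloor$ if $\Delta\le0$. By (1), $\epsilon\Delta=\chi_{s-1}(i)$. So the ceiling applies when $n_{j-1}-n_{s-1}$ is even, and the floor when it is odd. In both cases the exponent is $E_j(s,i)-E_{j-1}(s,i)$. ∎

A nested decomposition is determined by its multiplicities. Taking $e=d$ therefore gives
$$M\otimes\mathbb Z_p\cong L\otimes\mathbb Z_p\quad\text{for every }p.$$

**Proof of Theorem B.** The Wang sequence gives $H_{N-2}(K;\mathbb Z)\cong M/(t-1)M$ [Mi]. This finitely generated group has the same $p$-adic completions as
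$$L/(t-1)L=\bigoplus_j\mathbb Z/p_j(1),$$
so the two groups are isomorphic.

We have $p_j(1)=0$ exactly when $j\le\nu(1)$. For $m>1$, the number $\Phi_m(1)$ equals $p$ if $m$ is a power of $p$, and equals $1$ otherwise. Finally, (1) gives $\nu(q)=\nu(1)-(-1)^{N-|I_q|}b(I_q)$. Hence $p_{\nu(1)+j}(1)=d_j$. ∎

## 3. The global obstruction

For $k\ge1$, put
$$S_k=\{m:\nu(m)=k\},\qquad R_k=\mathbb Z[t]\Big/\Big(\prod_{m\in S_k}\Phi_m\Big).$$
The image of $M$ in $\bigoplus_{m\in S_k}M\otimes F_m$ is locally isomorphic to $R_k^k$. Let $D_k(M)$ be its $k$-th exterior power. This is an invertible $R_k$-module.

The next lemma is a standard argument from the theory of genera. It applies to any lattice that is locally isomorphic to a nested sum such as $L$.

**Lemma 2.** If every $D_k(M)$ is free, then $M\cong L$.

*Proof.* Identify $M\otimes\mathbb Q$ with $L\otimes\mathbb Q$. Then $M=gL$ for a finite adelic point $g$ of $\prod_m\mathrm{GL}_{\nu(m)}(F_m)$. The class of $D_k(M)$ is represented by the idele $(\det g_m)_{m\in S_k}$. After changing the identification, we may assume that it equals a unit $v_k$ of the profinite completion $\widehat R_k$.

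Units lift along surjections of semilocal rings, so $v_k$ lifts to a unit $\tilde v_k$ of $\widehat\Lambda_d$. Take $\tilde v_k=1$ if $k=0$ or $S_k=\emptyset$. Multiplication of the $j$-th summand of $\widehat L$ by $\tilde v_j/\tilde v_{j-1}$ is an automorphism with the same determinants as $g$. We may therefore assume $\det g=1$.

Strong approximation for $\mathrm{SL}_n$ now writes $g$ as a rational automorphism times an automorphism of $\widehat L$. ∎

**Proof of Theorem A.** The $p$-adic statement was proved in Section 2.

The polynomials with the given weights and degree and an isolated singularity form a nonempty Zariski open set. By Ehresmann's theorem we may therefore assume that $f$ has real coefficients. Complex conjugation then identifies $(M,t)$ with $(M,t^{-1})$.

The variation isomorphism [AGV] and Poincaré duality identify $M$ with its contragredient. Hence $M\cong M^\vee$, where $M^\vee=\operatorname{Hom}(M,\mathbb Z)$ and $t$ acts by its transpose.

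Each $\mathbb Z[t]/(p_j)$ has a unimodular pairing for which $t$ is self-adjoint. With respect to the sum of these pairings, $M=gL$ gives $M^\vee=(g^\dagger)^{-1}L$, and $\det g^\dagger=\det g$. Thus $D_k(M)\cong D_k(M)^{-1}$.

It follows that $D_{2k}(M\oplus M)=D_k(M)^{\otimes2}$ is free. Lemma 2, applied to $M\oplus M$, finishes the proof. ∎

To prove Theorem C we will construct a generator of each $D_k(M)$. By (1), edges inside $S_k$ correspond to eigenvalues missing from the singularities $f|_{V_e}$ with $e<d$. Sections 4 and 5 study the torsion at these missing eigenvalues.

## 4. Cyclotomic symbols and duality

For $y=\sum_bc_bt^b\in\Lambda_m$, put
$$\operatorname{ct}(y)=c_0,\qquad\langle y\rangle=\prod_{b\not\equiv0}(1-t^b)^{c_b}\in F_m^\times .$$
For $n\mid m$, write $y|_n$ for the image of $y$ in $\Lambda_n$. On a $p$-line, for $y\in\Lambda_{m_s}$ and $i<s$, put
$$\lambda_i(y)=\operatorname{ct}(y|_{m_i})-\operatorname{ct}(y).$$

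For each $y\in\Lambda_{m_j}$ there is a unit $\eta\in\Gamma_j^\times$ with
$$\langle y|_{m_s}\rangle\doteq\eta\prod_{i<s}\varphi_i^{\lambda_i(y|_{m_s})}\qquad(s\le j).\tag{3}$$
It suffices to check this for $y=t^b$ with $b>0$. If $m'\nmid b$, then $1-t^b$ is a unit of $\Gamma_j$ and all the exponents vanish. If $m'\mid b$ and $p^c\,\|\,b$, take $\eta=(1-x^b)/(1-x^{p^c})$. Its value is rational for $s\le c$, and $1-x^{p^c}=-\varphi_0\cdots\varphi_c$.

Call a family $Y(e,m)\in\Lambda_m$, indexed by $m\mid e\mid d$, **stratified** if there are elements $Y_c\in\Lambda_c$ with
$$Y(e,m)=\sum_{m\mid c\mid e}Y_c|_m .$$
As in (1), such a family satisfies
$$Y(e_j,m_s)|_{m_i}=Y(e_j,m_i)-Y(e_{s-1},m_i).\tag{4}$$

We now define a particular stratified family. Let $\zeta$ be the character $t\mapsto e^{2\pi i/m}$. Identify $\Lambda_m$ with the group of formal sums of $m$-th roots of unity.

Given a character $\ell$ of $G$ and a subgroup $H$, put $J=H\cap\ker\ell$. Choose $g\in H$ with $\ell(g)=e^{2\pi i/|H:J|}$, and set
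$$\sigma_\ell(G/H)=\begin{cases}[\zeta(g)]&\text{if }J\subseteq\ker\zeta,\\0&\text{otherwise.}\end{cases}$$
Extend $\sigma_\ell$ linearly to the Burnside ring of $G$. Write $[Y]$ for the equivariant Euler characteristic of a $G$-space $Y$.

Let $U$ be a coordinate subspace whose weights admit an isolated singularity of degree $d$, with Milnor fibre $W_U$. Put
$$X_U=[G/G]-[W_U],\qquad\Omega_U(\zeta)=-\sum_{z_i\text{ in }U}\sigma_{\ell_i}(X_U).$$
The class $X_U$ depends only on the weights, since the Euler characteristics of the fixed sets do. Write $\chi_U(\zeta)$ for the signed number of orbits in $X_U$ with stabiliser in $\ker\zeta$. This is $(-1)^{\dim U}$ times the multiplicity of the eigenvalue $\zeta(t)$.

The family $\Omega(e,m)=\Omega_{V_e}(\zeta)$ is stratified: the pair $(H,\ell_i)$ contributes to the stratum $c=|G:J|$. Also $\operatorname{ct}\Omega(e,m)=-n(e)\chi(e,m)$. By (1) and (4),
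$$\lambda_i(\Omega(e_j,m_s))=-(n_j-n_{s-1})\chi_{s-1}(i).$$
Separating the two parities of $n_j-n_{s-1}$, and writing $c^+=\max(c,0)$, we obtain
$$2E_j(s,i)=\lambda_i(\Omega(e_j,m_s))+(-1)^{n_j}\big(\nu_j(s)-\nu_j(i)\big)^+.\tag{5}$$

For positive reals, write $a\sim b$ if some positive integer power of $a/b$ is rational. The next lemma is an equivariant form of Milnor's duality for torsion.

**Lemma 3.** If $\nu(e,m)=0$, then $|\tau(e,m)|^2\sim|\langle\Omega(e,m)\rangle|$ at $t=e^{2\pi i/m}$.

*Proof.* We may assume $m>1$ and $V_e\ne0$. Write $V$ and $W$ for $V_e$ and $W\cap V_e$, and put $\sigma=\sum_{z_i\text{ in }V}\sigma_{\ell_i}$. In this proof $T$ denotes the absolute value of torsion with coefficients in $\zeta$. It is multiplicative in filtrations, and it can be computed from equivariant triangulations or handle decompositions [Il, Lü].

*Discs.* Let $(D_\ell,S_\ell)$ be the disc and circle of a character $\ell$. For a finite $G$-CW pair $Y$, with homology bases matched by the Thom isomorphism,
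$$T\big(Y\times(D_\ell,S_\ell)\big)\sim T(Y)\,|\langle\sigma_\ell[Y]\rangle|^{-1}.\tag{6}$$
Filtering by cells reduces this to $Y=G/H$. If $H\subseteq\ker\zeta$, the based complex is defined over $\mathbb Q$ and the symbol has value 1. Otherwise $G/H$ gives the zero complex, while $G\times_HS_\ell$ has chain complex $\mathbb Z[G/J]\xrightarrow{g-1}\mathbb Z[G/J]$. This proves (6).

*The boundary.* The sphere $S(V)$ is the union of $S^1\times_GW$ and an invariant tubular neighbourhood of the link. The link is $G$-diffeomorphic to $\partial W$. The sphere and the link are $\zeta$-acyclic, because the action of $G$ extends to a circle action.

Each cell orbit of $(W,\partial W)$ with stabiliser in $\ker\zeta$ contributes $|1-\zeta(t)|^{\pm1}$ to the torsion of $S^1\times_G(W,\partial W)$. The signed number of these orbits is zero. So (6) gives
$$T(\partial W)\sim T(S(V))\sim|\langle\sigma[G/G]\rangle| .$$

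*Duality.* Choose an invariant Morse function on $W$ that is constant and maximal on $\partial W$ [Wa]. Consider a critical orbit $G/H$, with negative and positive spaces $U^-$ and $U^+$. It gives a handle of $W$ and a dual handle of $(W,\partial W)$, namely
$$Y^\pm=G\times_H(D(U^\pm),S(U^\pm)).$$
Base their homology by orientation classes. Poincaré–Lefschetz duality makes the homology sequences of the two handle filtrations dual to each other. Since $\dim W$ is even, their contributions cancel. Hence
$$T(W)\,T(W,\partial W)\sim\prod T(Y^-)T(Y^+),$$
with the product taken over the critical orbits.

As real $H$-modules, $U^-\oplus U^+\oplus\mathbb C\cong V$. All fixed subspaces of $V$ have even real dimension, so $[Y^-]=[Y^+]$. A sum of real characters gives a complex defined over $\mathbb Q$. Also $\langle\sigma_\ell[Y^-]\rangle$ is rational when $\ell|_H$ is real. Applying (6) to the non-real characters gives
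$$T(Y^-)T(Y^+)\sim|\langle\sigma[Y^-]\rangle|^{-1}.$$
Therefore $T(W)T(W,\partial W)\sim|\langle\sigma[W]\rangle|^{-1}$.

Since $T(W)=T(\partial W)T(W,\partial W)$, we get $T(W)^2\sim|\langle\sigma(X_V)\rangle|$. The degree shift in $C^e$ gives $|\tau(e,m)|=T(W)^{-1}$, which proves the lemma. ∎

## 5. Missing eigenvalues

For each $i$, choose a monomial $z^{v_i}$ of degree $d$ as follows.

* If $w_i\mid d$, take the *Fermat monomial* $z_i^{a_i}$.
* Otherwise take a monomial $z_i^{a_i}z_j$ with $j\ne i$, and say that $i$ *points to* $j$. Such a monomial exists because the $z_i$-axis is not critical. Here $w_j<d/2$, since $w_i\nmid d$.

In both cases $a_i\ge2$, so the vectors $v_i$ are linearly independent. Let $\widetilde G\supseteq G$ be the finite group of diagonal maps fixing every $z^{v_i}$.

A **block** is either an index to which no other index points, or a cycle of pointers to which no outside index points. Thus a block is a Fermat variable, a *leaf* $x$ with monomial $x^ay$, or a cycle.

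For a block $C$, let $A_C\subseteq\widetilde G$ be the subgroup moving only the variables of $C$. It is cyclic and acts faithfully on each of these variables. It is nontrivial: its order is $a_i$ for a single index, and $\prod_{i\in C}a_i-(-1)^{|C|}$ for a cycle.

The next proof is a degeneration of the kind used for toric residues by Batyrev–Materov, Borisov and Karu. Write $\mathbf 1=(1,\dots,1)$.

**Lemma 4.** For some $f$ with the given weights and degree and an isolated singularity, the monomial $z^\gamma$ with $\gamma=\sum v_i-2\cdot\mathbf 1$ is nonzero in the Milnor algebra.

*Proof.* Suppose not. Write $f=\sum z^{v_i}+\sum c_vz^v$, where the second sum runs over the other monomials of degree $d$. The singularity is isolated for generic $c$, because rescaling the variables normalises the first $N$ coefficients. Substitute $z_i=\xi_i^{w_i}$ and put
$$\hat f=f+\sum\delta_i\xi_i^d,\qquad g_i=w_i\,\partial f/\partial z_i+d\delta_i\xi_i^{d-w_i},\qquad\theta_i=\xi_i\,\partial\hat f/\partial\xi_i=z_ig_i .$$

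Let $\rho(c,\delta)$ be the Grothendieck residue of $z^{\gamma+\mathbf 1}\xi^{-\mathbf 1}d\xi$ with respect to $g_1,\dots,g_N$. It is a rational function of $(c,\delta)$. It is regular at generic points of $\{\delta=0\}$, and by assumption it vanishes there.

Set each $c_v$ and each $\delta_i$ equal to a power $\varepsilon^\omega$. Choose the exponents $\omega$ positive and linearly independent over $\mathbb Q$, with those of the $\delta_i$ sufficiently large compared with the others. Then $\rho\to0$ as $\varepsilon\to0$. We now compute this limit in another way.

Take any sequence $\varepsilon\to0$ and any points $\xi\ne0$. Divide the terms of $\hat f(\xi)$ by the largest one, and pass to a convergent subsequence. The terms with nonzero limit have linearly independent exponent vectors. Indeed, the coefficients of an integer relation sum to zero by homogeneity. The corresponding product of terms is a power of $\varepsilon$ with a finite nonzero limit. By the choice of the $\omega$, the relation then involves only the $z^{v_i}$, so it is trivial.

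The vector $\theta$ is the sum of the terms of $\hat f$, each multiplied by its exponent vector. So $|\theta|$ is comparable to the largest term, and $\theta^{-1}(0)=\{0\}$ for small $\varepsilon$. For generic $\lambda\in\mathbb C^N$, the transformation law and the trace formula for residues give
$$\rho=\sum_{\theta(\xi)=\lambda}\frac{z^{v_1}\cdots z^{v_N}}{\det(\xi_j\,\partial\theta_i/\partial\xi_j)} .$$

Along a sequence of solutions, all terms of $\hat f$ are bounded. Since $\lambda$ is generic, exactly $N$ of them have nonzero limits after passing to a subsequence. Let $A$ be their exponent matrix. By Cauchy–Binet, the denominator tends to $(\det A)^2$ times the product of these limits.

Thus a summand tends to $(\det A)^{-2}>0$ if the surviving terms are the $z^{v_i}$, and tends to $0$ otherwise. The first case occurs, because the system at $\varepsilon=0$ has a nondegenerate solution in the torus. This contradicts $\rho\to0$. ∎

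The splitting used next resembles the interior partitions in the work of Larson, Payne and Stapledon on local $h$-vectors.

**Lemma 5.** If a character $\psi$ of $\widetilde G$ is nontrivial on every $A_C$, then $\psi|_G$ occurs in $M\otimes\mathbb C$.

*Proof.* Represent $\psi$ by an integer vector $\alpha=\sum\beta_iv_i$. The rational numbers $\beta_i$ are determined modulo $\mathbb Z$. The hypothesis says that each block contains an index with $\beta_i\notin\mathbb Z$. Every index can therefore be reached from such an index by following pointers.

Choose the non-integral $\beta_i$ in $(0,1)$. Treat the other indices $j$ in order of increasing distance from these. Choose $\beta_j\in\{0,1\}$ different from $\beta_i$, for some previously treated $i$ pointing to $j$.

Then both $\alpha$ and $\alpha'=\sum(1-\beta_i)v_i$ have positive integer coordinates, and $z^{\alpha-\mathbf 1}z^{\alpha'-\mathbf 1}=z^\gamma$. By Lemma 4, $z^{\alpha-\mathbf 1}dz$ is nonzero in $\Omega^N/df\wedge\Omega^{N-1}$ for some $f$. This space has the same $G$-character as $M\otimes\mathbb C$ [St], and that character depends only on the weights. ∎

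The following consequence is in the spirit of Brieskorn's graph criterion.

**Lemma 6.** Suppose a character $\zeta$ of $G$ does not occur in $M\otimes\mathbb C$. Put $B_C=A_C\cap\ker\zeta$. Then there is a set $\mathcal C$ of blocks of one of two kinds:

(i) $\mathcal C=\{C\}$ and $B_C=A_C$.

(ii) $|\mathcal C|\ge2$ and $|A_C:B_C|=2$ for $C\in\mathcal C$. Moreover, $G$ contains an element $\iota\in\prod_{C\in\mathcal C}(A_C\setminus B_C)$ with $\zeta(\iota)=(-1)^{|\mathcal C|-1}$.

*Proof.* Suppose (i) fails, and divide all groups by $\prod B_C$. Then each $A_C$ is nontrivial and meets $\ker\zeta$ trivially. Choose a nontrivial Sylow subgroup $P_C\subseteq A_C$, of odd order whenever possible.

For a prime $p$, let $P$ be the product of those $P_C$ that are $p$-groups, and put $H=G\cap P$. For some $p$, the character $\zeta|_H$ has no extension to $P$ that is nontrivial on every factor. Otherwise these extensions would combine with $\zeta$ and extend to $\widetilde G$, contradicting Lemma 5. Fix such a prime.

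The cyclic $p$-group $H$ projects injectively to some factor $P_1$. Choose arbitrary nontrivial characters $\psi_C$ of the other factors. The character $\zeta\prod\psi_C^{-1}$ of $H$ can extend only to the trivial character of $P_1$. Hence $H\cong P_1$, and $\zeta=\prod\psi_C$ on $H$ for every such choice.

It follows that every other factor to which $H$ projects nontrivially has order 2. There is at least one such factor, since otherwise $P_1=H\subseteq\ker\zeta$. So $p=2$. A generator $\iota$ of $H$ satisfies $\iota^2\in P_1\cap\ker\zeta=1$. Take $\mathcal C$ to be the support of $\iota$. By the choice of the $P_C$, these blocks have $A_C=P_C$, and (ii) follows. ∎

**Proof of Theorem D.** Suppose $\nu(d)=0$. For a faithful $\zeta$, every $B_C$ is trivial, so (ii) holds. Then $\iota$ is the involution of $G$, and it moves an even number of blocks.

Suppose also $\nu(d/2)=0$. A character of order $d/2$ has kernel $\langle\iota\rangle$, which meets every $A_C$ trivially. So (ii) holds again, with the same $\iota$ and $\mathcal C$. It requires $\zeta(\iota)=-1$, a contradiction. ∎

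Let $\bar\Lambda_m$ be the quotient of the additive group $\Lambda_m$ by all elements $t^b-t^{-b}$. It is free abelian. The maps $\operatorname{ct}$, $\lambda_i$ and $|\langle\,\cdot\,\rangle|$ descend to it.

**Proposition 7.** If the weights are not exceptional, $e<d$ and $\nu(e,m)=0$, then $\Omega(e,m)\in2\bar\Lambda_m$.

*Proof.* We show by induction on $\dim U$ that $\chi_U(\zeta)=0$ implies that $\Omega_U(\zeta)$ is even, modulo the relations $[\xi]=[\xi^{-1}]$. Here $U\subseteq V_e$ is any coordinate subspace whose weights admit an isolated singularity of degree $d$.

If $\zeta$ is nontrivial on the kernel of the action on $U$, then $\Omega_U(\zeta)=0$. This covers $U=0$. Otherwise divide $G$ by that kernel and apply Lemma 6 to $U$. (Lemmas 4–6 are also valid in one variable.)

*Case 1: $\mathcal C$ contains no leaf.* Let $U_0$ be spanned by the variables of $\mathcal C$, and let $U'$ be its coordinate complement. Put $A=\prod_{\mathcal C}A_C$, $B=\prod_{\mathcal C}B_C$ and $G_0=G\cap A$. Then $U'$ is the fixed space of $G_0$, so its weights admit an isolated singularity.

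Restriction to $U_0$ maps $G$ into $A$, and its image is $G_0$. This is clear in case (i). In case (ii), the image in the elementary 2-group $A/B$ is cyclic, so it is generated by $\iota$. Hence $G=G_0\times G'$, where $G'$ acts only on $U'$.

Write $\zeta=\zeta_0\zeta'$ accordingly. From $X_U=X_{U_0}X_{U'}$ we get $\chi_U(\zeta)=\chi_{U_0}(\zeta_0)\chi_{U'}(\zeta')$ and
$$\Omega_U(\zeta)=\chi_{U_0}(\zeta_0)\,\Omega_{U'}(\zeta')+\chi_{U'}(\zeta')\,\Omega_{U_0}(\zeta_0).$$
If $\chi_{U'}(\zeta')=0$, use the induction hypothesis. Otherwise $\chi_{U_0}(\zeta_0)=0$, so $\operatorname{ct}\Omega_{U_0}(\zeta_0)=0$. If $\zeta_0=1$, this finishes the case.

If $\zeta_0\ne1$, then it has order 2, and the elements of $G_0\setminus B$ fix only the origin of $U_0$. So $G/G$ is the only orbit in $X_{U_0}$ whose stabiliser is not contained in $\ker\zeta_0$. Therefore
$$\Omega_{U_0}(\zeta_0)=-(\dim U_0)[-1],\qquad\chi_{U_0}(1)=\chi_{U_0}(\zeta_0)+1=1.$$
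The second equality forces $\dim U_0$ to be even.

*Case 2: (i) holds for a leaf with monomial $x^ay$.* Put $A=A_C\subseteq\ker\zeta$. Every monomial of degree $d$ is $A$-invariant, and $x^a$ has weight greater than $d/2$. After a graded change of the coordinate $y$, a generic polynomial is therefore $f=g+x^ay$, with $g$ independent of $x$.

Let $U'=\{x=y=0\}$. Then $g|_{U'}$ has an isolated singularity. Indeed, a critical point of $g|_{U'}$ gives one of $f$ on setting $x^a=-\partial g/\partial y$.

We have $X_U=[\{f\ne1\}]=X_{U'}+[Y]$, where $Y=\{y\ne0,\ f\ne1\}$. For the stabiliser $H$ of a point of $Y$, and every coordinate character $\ell$,
$$\sigma_\ell(G/H)=\sigma_\ell(G/HA).$$
For $\ell\ne\ell_x$ this holds because $A\subseteq\ker\ell\cap\ker\zeta$. For $\ell_x$, either $H\supseteq A$ or $H\subseteq\ker\ell_x$. In the second case both sides are $[1]$ if $H\subseteq\ker\zeta$, and $0$ otherwise.

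The functions $y$ and $f-1$ give $Y/A\cong U'\times\mathbb C^*\times\mathbb C^*$, with trivial action on the last factor. So $[Y/A]=0$, and $Y$ contributes nothing to $\Omega_U(\zeta)$ or to $\chi_U(\zeta)$. Hence $\chi_{U'}(\zeta)=0$ and
$$\Omega_U(\zeta)=\Omega_{U'}(\zeta)-\sigma_{\ell_x}(X_{U'})-\sigma_{\ell_y}(X_{U'}).$$
All stabilisers in $X_{U'}$ contain $A$, so $\sigma_{\ell_x}(X_{U'})=\sigma_{\ell_x^a}(X_{U'})$. Since $\ell_y=\ell_x^{-a}$, the last two terms agree up to inversion. The induction hypothesis finishes the case.

*Case 3: (ii) holds and $\mathcal C$ contains a leaf with monomial $x^ay$.* We show that this cannot happen. Here $a$ is even and $w_x\nmid d$. The group $\ell_x(G)$ contains all $a$-th roots of unity, so $u_x=au_y$. Since the weights are not exceptional, $\dim U\le3$.

So the variables are $x$, $y$ and a second block $x'$. The $y$-axis is the fixed space of $\iota$, so $w_y\mid d$.

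If $x'$ is a Fermat variable, then $G\to A_{x'}/B_{x'}$ is a homomorphism that is nontrivial on $\iota$. Thus $\iota$ is not a square in $G$, and $u_y$ is odd. Then $w_x/d=(u_y-1)/(au_y)$ is not in lowest terms, contradicting $u_x=au_y$.

Otherwise $x'$ has monomial $x'^{a'}y$. Invariance under $B_x$, $B_{x'}$ and $\iota$ shows that every monomial of degree $d$ has even degree in $x^{a/2}$ and $x'^{a'/2}$. Both have weight strictly between $d/4$ and $d/2$. So $y$ divides every monomial, which is impossible for an isolated singularity in three variables. ∎

## 6. Proof of Theorem C

Assume that the weights are not exceptional. Put $Z_e=\{m\mid e:\nu(e,m)=0\}$. The ordering used in the next lemma is the "excellent order" of Hertling and Mase [HM1, HM2].

**Lemma 8.** For each $n$, the multiples of $n$ in $Z_e$ form an empty or edge-connected set. Consequently, any family $y_m\in\bar\Lambda_m$ ($m\in Z_e$) that is compatible with restriction along edges comes from one element of $\bar\Lambda_e$.

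*Proof.* Fix $p$ and $s$. By (1), the difference $\nu_a(s)-\nu_a(i)$ is either $\ge0$ for all $i<s$ on all $p$-lines, or $\le0$ for all of them. So among the levels $s\ge v_p(n)$ there is one that minimises $\nu(e,\cdot)$ on every $p$-line. Moving each prime exponent in turn to its minimising level stays in $Z_e$ and ends at a fixed divisor. This proves connectedness.

For the second claim, it suffices to find a decomposition $\bar\Lambda_e=\bigoplus_{n\mid e}Q_n$ with the following property: restriction to $\bar\Lambda_m$ kills $Q_n$ for $n\nmid m$, and is an isomorphism on $\bigoplus_{n\mid m}Q_n$. The $Q_n$-component of $y_m$ is then constant on the multiples of $n$ in $Z_e$.

For odd $p$, symmetric residues give sections of $\mathbb Z/p^j\to\mathbb Z/p^{j-1}$ that commute with negation. Tensoring the resulting splittings gives an inversion-invariant decomposition of the required kind for the odd part of $e$. After tensoring with $\mathbb Z[\mathbb Z/2^s]$ and dividing by inversion, each summand gives a tower in $s$ of surjections of free abelian groups. Splitting these towers gives the $Q_n$. ∎

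Call a stratified family $\Psi$ **good at $e$** if, for all $m\in Z_e$,

(a) $2\Psi(e,m)=\Omega(e,m)$ in $\bar\Lambda_m$, and

(b) $\tau(e,m)\doteq\langle\Psi(e,m)\rangle$.

**Lemma 9.** Suppose $\Psi$ is good at every proper divisor of $e$. Let $S$ be a level set of $\nu(e,\cdot)$, and let $m_r$ be its largest element on a given $p$-line. Then there is a single unit $\eta\in\Gamma_r^\times$ such that, for all $m_s\in S$ on this line,
$$\frac{\tau(e,m_s;h_a(s))}{\langle\Psi(e,m_s)\rangle}\doteq\eta\prod_{i<s}\varphi_i^{E_a(s,i)-\lambda_i(\Psi(e,m_s))}.$$

*Proof.* Combine (2) with (3), applied to the strata of $\Psi$. We obtain units $\eta_l\in\Gamma_l^\times$ such that, for $s\le j\le a$,
$$\frac{\tau(e_j,m_s;h_j(s))}{\langle\Psi(e_j,m_s)\rangle}\doteq\eta_s\cdots\eta_j\prod_{i<s}\varphi_i^{E_j(s,i)-\lambda_i(\Psi(e_j,m_s))}.$$
If $m_s\in S$ and $s<r$, then $\nu_{r-1}(s)=0$ by (1). Take $j=r-1$. The exponents vanish by (a) and (5), and the left side is rational by (b). So $\eta_s\cdots\eta_{r-1}\doteq1$ at $m_s$. Hence $\eta=\eta_r\cdots\eta_a$ works. ∎

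**Proposition 10.** There is a stratified family $\Psi$ that is good at every proper divisor of $d$.

*Proof.* We construct $\Psi_e$ by induction on $e<d$, and put $\Psi_d=0$. For $m\in Z_e$, Proposition 7 allows us to define
$$y_m=\tfrac12\Omega(e,m)-\sum_{m\mid c\mid e,\ c\ne e}\Psi_c|_m\ \in\bar\Lambda_m .$$
If $m_i,m_s\in Z_e$ form an edge, then $m_i\in Z_{e_{s-1}}$ by (1). So (4) and the induction hypothesis give $y_{m_s}|_{m_i}=y_{m_i}$. By Lemma 8 we can choose $\Psi_e$ so that (a) holds.

Put $\rho(m)=\tau(e,m)/\langle\Psi(e,m)\rangle$, and apply Lemma 9 to $S=Z_e$. The exponents vanish by (5). So at every prime, $\rho(m)$ is a rational number times a unit. Hence it is a rational number times a unit $\upsilon$ of $\mathbb Z[t]/(\Phi_m)$.

By Lemma 3, some power of $\upsilon\bar\upsilon$ is rational. Therefore $\upsilon\bar\upsilon=1$, and $\upsilon$ is a root of unity by Kronecker's theorem. Thus $\rho(m)\doteq t^{b(m)}$ for some integer $b(m)$.

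Let $m_i,m_s$ be an edge in $Z_e$. The two values of the unit in Lemma 9 agree modulo $(\varphi_i,\varphi_s)=(\varphi_i,p)$. So the root of unity $\omega=t^{b(m_i)-b(m_s)}\in F_{m_i}$ is congruent modulo $p$ to a rational $p$-adic unit.

If $p$ is odd, conjugation gives $\omega^2\equiv1\pmod p$. If $p=2$, then $\omega\equiv1\pmod2$. In both cases $\omega^2=1$. Hence
$$2b(m_s)\equiv2b(m_i)\pmod{m_i}.$$

By Lemma 8, any $m,\tilde m\in Z_e$ are connected in $Z_e$ through multiples of $\gcd(m,\tilde m)$. So $2b(m)\equiv2b(\tilde m)$ modulo this gcd. The Chinese remainder theorem, with moduli $m/\gcd(m,2)$, gives one integer $b$ with $\rho(m)\doteq t^b$ for all $m\in Z_e$.

Replace $\Psi_e$ by $\Psi_e+t^b-t^{-b}$. This preserves (a) and multiplies each $\langle\Psi(e,m)\rangle$ by $\pm t^b$. Now (b) holds as well. ∎

The last lemma extends Swan's observation that Swan modules of cyclic groups are free.

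**Lemma 11.** An invertible fractional ideal of $R_k$ is principal if, at each prime $p$, it is generated by an element of $\prod_{m\in S_k}\mathbb Q^\times$.

*Proof.* By weak approximation, we can multiply by a tuple of rational numbers so that the ideal is trivial at all primes dividing $d$. At primes $p\nmid d$, the order $R_k$ is maximal. The ideal is therefore a product of powers of ideals $\mathfrak a_{p,m}$ with $p\nmid d$, where $\mathfrak a_{p,m}$ is $(p)$ on the component $m$ at the prime $p$ and is trivial elsewhere.

The element $\Phi_{pm}(t)$ generates $\mathfrak a_{p,m}$. Indeed, its value at a primitive $n$-th root of unity, for $n\mid d$, is $p$ times a unit if $n=m$, and is a unit otherwise. ∎

**Completion of the proof.** Take $\Psi$ from Proposition 10, fix $k\ge1$, and put $\Theta=\Omega-2\Psi$. For $m\in S_k$ and $n\mid m$, define
$$I(m,n)=\operatorname{ct}\big(\Theta(d,m)|_n\big)+(-1)^N(k-\nu(n))^+ .$$

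On a $p$-line for $e=d$, these integers have two properties. First, for $m_s\in S_k$ and $i<s$, formula (5) gives
$$I(m_s,m_i)-I(m_s,m_s)=2\big(E_a(s,i)-\lambda_i(\Psi(d,m_s))\big).\tag{7}$$
Second, suppose that also $m_i\in S_k$. Then $m_i\in Z_{e_{s-1}}$, so (4) and (a) give
$$I(m_s,n)=I(m_i,n)\qquad\text{for all }n\mid m_i.\tag{8}$$

Let $t_p$ be the $p$-primary component of $t\in G$. For $n\mid d$, put
$$\pi_n=\prod_{p\mid d,\ p\nmid n}t_p\ \prod_{p^j\|n,\ j\ge1}\big(t_p^{p^j}-t_p^{p^{j-1}}\big)\ \in\Lambda_d .$$
Then $\pi_n|_m=0$ unless $n\mid m$. Also $\operatorname{ct}(\pi_n|_m)$ equals $1$ for $m=n$, and $0$ otherwise. Define
$$\Xi(m)=\sum_{n\mid m}\lfloor I(m,n)/2\rfloor\,\pi_n|_m\qquad(m\in S_k).$$

The difference in (7) is even, so
$$\lambda_i(\Xi(m_s))=E_a(s,i)-\lambda_i(\Psi(d,m_s)).$$
By (8), the elements $\Xi(m_s)$ on a line are restrictions of the single element $\Xi(m_r)$, where $m_r$ is the largest element of $S_k$ on that line. Formula (3) and Lemma 9 therefore give one unit $\eta\in\Gamma_r^\times$ with
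$$\tau(d,m_s;h_a(s))\doteq\eta\,\langle\Psi(d,m_s)+\Xi(m_s)\rangle\qquad(m_s\in S_k).\tag{9}$$

For $m\in S_k$, choose a generator $\varepsilon(m)$ of $\bigwedge^k(M\otimes F_m)$ such that
$$\tau(d,m;\varepsilon(m))=\langle\Psi(d,m)+\Xi(m)\rangle .$$
This choice does not depend on $p$. Write $D_k(M)=\mathfrak a\,\varepsilon$, where $\mathfrak a$ is an invertible fractional ideal of $R_k$.

By Lemma 1, the elements $h_a(s)$ together generate the factor of $D_k(M)\otimes\mathbb Z_p$ belonging to each $p$-line. So (9) shows that $\mathfrak a$ is generated at every prime by a tuple of rational numbers. By Lemma 11, $D_k(M)$ is free. Lemma 2 now gives $M\cong L$. ∎
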